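\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\e}{\varepsilon}
\newcommand{\hW}{\widehat W}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

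\begin{document}
\title[Fluctuations of the discontinuous TASEP]{The fluctuation exponent $3/8$ for TASEP with space-time discontinuities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fluctuations of the totally asymmetric simple exclusion process, and of the equivalent last passage model, when the rates are sampled from a piecewise smooth speed function. Suppose that the macroscopic maximiser is nondegenerate and runs for some time along a discontinuity curve. We prove that KPZ scaling then fails. The law of large numbers has a correction of order $n^{1/2}$, and the fluctuations are Gaussian of order $n^{3/8}$. The leading correction and the limiting variance are explicit integrals along the curve, multiplied by two positive universal constants defined from the directed landscape. If the maximiser only crosses the discontinuities, the error in the law of large numbers is at most $n^{1/3+\e}$.

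The two-phase TASEP, with one constant rate on each half-line, is a borderline case. We show that its current across the discontinuity has GSE Tracy--Widom fluctuations. In the adjacent region of constant density, the limit law of the passage time is a sum of independent GSE and GOE variables.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A hydrodynamic limit describes a particle system to first order. The next question is the size and the law of the error, and the answer assigns the system to a universality class. For the totally asymmetric simple exclusion process (TASEP) with constant rates, both questions have been settled through its description as last passage percolation (LPP) with exponential weights. Rost \cite{Rost} found the limit shape $(\sqrt{u_1}+\sqrt{u_2})^2$. Johansson \cite{Joh00} showed that passage times over distance $n$ fluctuate on the Kardar--Parisi--Zhang (KPZ) scale $n^{1/3}$, with the GUE Tracy--Widom law. The joint scaling limit of all passage times is the directed landscape \cite{DOV,DV}.

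This paper asks what becomes of the fluctuations when the rates vary on the macroscopic scale and have jumps.

\subsection{Inhomogeneous rates}
Laws of large numbers were proved for LPP with a continuous speed function by Rolla and Teixeira \cite{RT}, and with a discontinuous one by Calder \cite{Cal} and by Ciech and Georgiou \cite{CG}. Georgiou, Kumar and Sepp\"al\"ainen \cite{GKS} obtained the hydrodynamic limit of TASEP with discontinuous site rates and computed the profiles of the two-phase model. Butt, Georgiou and Scalas \cite{BGS} allow the rate to depend discontinuously on both the site and the height. Theirs is the model we consider.

Much less is known about fluctuations. There are exact formulas when the LPP rates have the form $a_i+b_j$ \cite{BP,Emr}, and for some relatives of TASEP in inhomogeneous space \cite{KPS,Pet}. None is known for TASEP with general site rates. For a single slow bond, Basu, Sidoravicius and Sly \cite{BSS} showed that the geodesic is pinned to the defect, with Gaussian fluctuations of order $n^{1/2}$. We know of no fluctuation theorem that captures the effect of a macroscopic discontinuity in the models of \cite{GKS,BGS}.

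\subsection{Confined paths}
The closest earlier results concern homogeneous LPP under a constraint. Dey, Joseph and Peled \cite{DJP} restricted Poisson LPP to a prescribed strip of width $n^\gamma$, $\gamma<2/3$. They obtained a deficit $n^{1-\gamma+o(1)}$ in the mean, variance $n^{1-\gamma/2+o(1)}$, and a Gaussian limit. Basu, Ganguly and Hammond \cite{BGH} forced the path to enclose a large area, and found facets of length $n^{3/4+o(1)}$ with local roughness $n^{1/2+o(1)}$. Paths restricted to a half-plane give the GSE Tracy--Widom law \cite{BR,BBCS}, and the full scaling limit of half-space models is constructed in \cite{DZ}.

\subsection{Contributions}
Geodesics prefer low rates, so the fast side of a discontinuity curve acts as a wall. The curvature of the wall, or the gradient of the speed, can press the maximiser against it. Our main result, Theorem \ref{thm:main}, says that in this case
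\[
G_n=n\Gamma-M_n\,n^{1/2}+\Sigma\, n^{3/8}\,\mathcal N_n ,
\]
where $M_n$ is deterministic, $M_n\to M>0$, and $\mathcal N_n$ is asymptotically standard normal. Both $M$ and $\Sigma$ are explicit up to universal factors. This happens for open sets of endpoints, already for a speed function with two values (Example \ref{ex:disc}). It also describes the current through a discontinuous bottleneck (Example \ref{ex:bottle}).

The exponents come from a simple balance. A path that stays within distance $w$ of the wall loses about $1/w$ per step through confinement, and about $w/n$ per step because it is not on the maximiser. So $w\approx n^{1/2}$, and the path renews itself after time $w^{3/2}=n^{3/4}$. There are $n^{1/4}$ such stretches, and each fluctuates by $n^{1/4}$. In the terms of \cite{DJP}, the model selects $\gamma=1/2$ by itself.

The proof has three parts.
\begin{enumerate}
\item On the time scale $n^{3/4}$ the model converges to the directed landscape on a half-line with a linear potential. A shear converts the curvature of the wall into part of that potential, much as the Cameron--Martin formula does for Brownian motion above a parabola \cite{FS}.
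\item Passage times along the wall are additive up to errors of order $n^{1/4}$, with no logarithmic loss. A dyadic decomposition, as used by Chatterjee and Dey \cite{CD} for thin cylinders, then gives the central limit theorem with its exact variance.
\item Away from the wall, a smooth speed function agrees to first order along the maximiser with a solvable one, $a(u_1)+b(u_2)$. This shows that the rest of the path contributes $o(n^{3/8})$.
\end{enumerate}
In the two-phase model of \cite{GKS} nothing presses the path against the wall. The first part still applies, and it leads to the exact limit laws of Theorem \ref{thm:two}.

\subsection{Structure of the paper}
Section \ref{sec:results} defines the model and states the results. Section \ref{sec:hom} collects estimates for homogeneous LPP. Section \ref{sec:wall} proves the central limit theorem along a discontinuity curve, and Section \ref{sec:global} deduces the main theorem. Section \ref{sec:two} treats the two-phase model. Appendix \ref{app} proves the estimates we need for rates $a_i+b_j$.

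The letters $C$ and $\kappa$ denote large and small positive constants that may change from line to line. We write w.h.p.\ for ``with probability tending to one'' and $\Rightarrow$ for convergence in law.

\section{Model and Results}\label{sec:results}

\subsection{Last passage percolation with interfaces}
We use the rotated lattice $\mathbb L=\{(s,x)\in\Z^2:s+x\text{ even}\}$. The point $(s,x)$ is the site $(u_1,u_2)=(\frac{s+x}2,\frac{s-x}2)$ of the corner growth model, and we call $s$ its time. A lattice path takes steps $(1,\pm1)$ and is identified with its linear interpolation $\pi(s)$.

Let $\{\tau_w\}_{w\in\mathbb L}$ be independent exponential variables of rate $1$. Let $c:\R^2\to(0,\infty)$ be lower semicontinuous and locally bounded. Define
\[
W(\pi)=\sum_{w\in\pi}\frac{\tau_w}{c(w/n)},\qquad G_n(u,v)=\max_{\pi:u\to v}W(\pi).
\]
Sums over a path omit its first vertex, so weights add under concatenation.

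In these coordinates Rost's shape function is $\gamma(s,x)=s\,h(x/s)$, where $h(p)=1+\sqrt{1-p^2}$. For $|p|<1$ let $h_p(q)=h(p)+h'(p)(q-p)$ be the tangent line at $p$. Since $h''\le-1$,
\begin{equation}\label{eq:concave}
h_p(q)\ge h(q)+\tfrac12(q-p)^2,\qquad |q|\le1 .
\end{equation}
The macroscopic passage time of \cite{CG,BGS} is
\[
\Gamma(\bp)=\sup_y I(y),\qquad I(y)=\int\frac{h(y'(s))}{c(s,y(s))}\,ds,
\]
where we take the supremum over $1$-Lipschitz paths from $0$ to $\bp$.

\begin{definition}
A smooth curve is an \emph{interface} if there are smooth functions $c_+>c_->0$ near it such that $c=c_-$ on the curve and on one side of it, and $c=c_+$ on the other side. The first side, together with the curve, is the \emph{slow side}. The other is the \emph{fast side}.
\end{definition}

Consider an interface $x=g(s)$ with $|g'|<1$. Reflecting $x$ if necessary, let the slow side be $\{x\ge g(s)\}$. The \emph{force} on the interface is
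\begin{equation}\label{eq:force}
F(s)=\frac{d}{ds}\,\frac{h'(g'(s))}{c_-(s,g(s))}+h(g'(s))\,\frac{\partial_xc_-}{c_-^2}(s,g(s)).
\end{equation}
For smooth compactly supported $\varphi\ge0$ we have $I(g+\e\varphi)=I(g)-\e\int F\varphi+O(\e^2)$ as $\e\downarrow0$. Hence $F\ge0$ wherever a maximiser follows the interface.

\begin{assumption}[Nondegenerate maximiser]\label{ass}
There is a path $y^*$ from $0$ to $\bp$ with the following properties.
\begin{enumerate}
\item For some $\kappa>0$, every path $y$ from $0$ to $\bp$ satisfies $I(y)\le I(y^*)-\kappa\|y-y^*\|_\infty^2$.
\item $y^*$ consists of finitely many smooth closed arcs with slopes in $(-1,1)$. Each arc is either \emph{gliding}, meaning that it lies in an interface and $F>0$ on it, or \emph{free}, meaning that $c$ is smooth near each of its points other than its junctions with other arcs.
\item Each junction lies on an interface and has one of three types.
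\begin{itemize}
\item \emph{Refraction}: two free arcs meet the interface transversally, from opposite sides.
\item \emph{Grazing}: a gliding arc meets a free arc that lies on the slow side and has the same slope at the junction.
\item \emph{Corner}: a gliding arc meets a free arc that lies on the fast side and is transversal to the interface.
\end{itemize}
\end{enumerate}
\end{assumption}

Let $\cL$ be the directed landscape \cite{DOV}. The length $\|f\|_\cL$ of a continuous path $f$ is the infimum over partitions of $\sum_k\cL(f(t_{k-1}),t_{k-1};f(t_k),t_k)$. Let $\cF[t_1,t_2]$ be the set of continuous $f\ge0$ on $[t_1,t_2]$ that vanish at both ends, and put
\[
\cH(t,\phi)=\sup_{f\in\cF[0,t]}\Big\{\|f\|_\cL-\phi\int_0^tf\Big\}.
\]

\begin{proposition}[Universal constants]\label{prop:const}
The limits
\[
\lambda=-\lim_{t\to\infty}t^{-1}\,\E\,\cH(t,1),\qquad \sigma^2=\lim_{t\to\infty}t^{-1}\Var\cH(t,1)
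\]
exist and lie in $(0,\infty)$.
\end{proposition}

The KPZ scaling constants in direction $p$ are
\[
\vartheta(p)=\frac{2h(p)^2}{\sqrt{1-p^2}},\qquad \nu(p)=\frac{h(p)}{1-p^2}.
\]
On a gliding arc evaluate them at $p=g'(s)$, and define
\begin{equation}\label{eq:MS}
\phi=\frac{c_-F}{\nu\vartheta},\qquad M=\lambda\int\frac{\vartheta\,\phi^{1/2}}{c_-}\,ds,\qquad \Sigma^2=\sigma^2\int\frac{\vartheta\,\phi^{1/4}}{c_-^2}\,ds,
\end{equation}
where the integrals run over all gliding arcs. Finally, let $\bar p$ be the terminal slope of $y^*$, and let $\xi(s,x)=(h_{\bar p}(0)s+h'(\bar p)x)/c(\bp)$.

\begin{theorem}[Fluctuations of the passage time]\label{thm:main}
Let Assumption \ref{ass} hold, and let $v_n=n\bp+O(n^{1/2})$ be points of $\mathbb L$. If the last arc is gliding, suppose that $v_n/n$ is within $O(1/n)$ of the slow side. Put
\[
\overline G_n=G_n(0,v_n)-n\Gamma(\bp)-\xi(v_n-n\bp).
\]
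\begin{enumerate}
\item If $y^*$ has a gliding arc, then $M,\Sigma>0$ and there are numbers $M_n\to M$, not depending on the choice of $v_n$, such that
\[
\frac{\overline G_n+M_n\,n^{1/2}}{n^{3/8}}\Rightarrow\mathcal N(0,\Sigma^2).
\]
\item If $y^*$ has no gliding arc, then $|\overline G_n|\le n^{1/3+\e}$ w.h.p.\ for every $\e>0$.
\end{enumerate}
\end{theorem}

\begin{example}[A fast disc]\label{ex:disc}
Let $c=c_+$ on an open disc and $c=c_-$ elsewhere, for constants $c_+>c_-$. Take a segment from $0$, with slope in $(-1,1)$, that touches the disc at an interior point of the segment. Let $\bp$ be any point close enough to its endpoint for which $[0,\bp]$ cuts the disc. Let $y^*$ be the taut string around the small cap. It has one gliding arc, with $F=h''(g')g''/c_->0$, and two grazing junctions.

We check Assumption \ref{ass}(1). Paths far from $[0,\bp]$ satisfy it by \eqref{eq:concave} and $c\ge c_-$. For a nearby path, replace each excursion into the disc by the corresponding boundary arc. That arc is almost straight, so the gain is at least a constant times its duration. For the resulting path $y$, \eqref{eq:concave} and integration by parts give
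\[
I(y)\le I(y^*)-\int F\,(y-y^*)-\frac1{2c_-}\int(y'-y^{*\prime})^2,
\]
where the first integral is over the gliding arc and is nonnegative. So Theorem \ref{thm:main}(1) applies to an open set of endpoints.
\end{example}

\begin{remark}
We have no rate for the convergence $M_n\to M$, so we cannot replace $M_n$ by $M$ in the theorem. Equivalently, $G_n$ may be centred at its median. We do not compute $\lambda$ or $\sigma$.
\end{remark}

\subsection{The discontinuous TASEP}
In \cite{BGS} the height $z_i^n$ decreases by one at rate $\tilde c(i/n,-z^n_i/n)$, provided that all increments $z^n_i-z^n_{i-1}$ stay in $\{0,1\}$. In our coordinates $\tilde c(x,y)=c(x+2y,x)$. We take step initial data, $z^n_i(0)=\min(i,0)$. The usual coupling with LPP gives
\begin{equation}\label{eq:coupling}
\{-z_i^n(t)>j\}=\big\{\tau_0/c(0)+G_n\big(0,(i+2j,i)\big)\le t\big\}.
\end{equation}

\begin{corollary}[Fluctuations of the height]\label{cor:tasep}
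Let $\bp=(x+2y,x)$ satisfy Assumption \ref{ass} with at least one gliding arc. Suppose that the last arc is free or has slope identically $0$. Let $t=\Gamma(\bp)$, and let $\mathsf j=c(\bp)/(2h_{\bar p}(0))$ be the local current. Then
\[
\frac{-z^n_{\lfloor nx\rfloor}(nt)-ny-\mathsf j\,M_n\,n^{1/2}}{n^{3/8}}\Rightarrow\mathcal N(0,\mathsf j^2\Sigma^2).
\]
\end{corollary}

\begin{example}[A bottleneck]\label{ex:bottle}
Let $\tilde c$ depend only on $x$ and attain its minimum $c_0$ at $0$. Suppose that it is smooth up to $0$ from both sides, with $\tilde c(0-)>\tilde c(0+)=c_0$ and $\tilde c'(0+)>0$. By \eqref{eq:concave}, Assumption \ref{ass} holds with $y^*\equiv0$. Here $\phi=\tilde c'(0+)/(8c_0)$. The number of particles that cross the bottleneck by time $nt$ is
\[
\frac{c_0t}{4}\,n+\big(\lambda c_0t\,\phi^{1/2}+o(1)\big)\,n^{1/2}+\frac\sigma2\,(c_0t)^{1/2}\phi^{1/8}\,n^{3/8}\,\mathcal N_n,
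\]
where the $o(1)$ is deterministic and $\mathcal N_n\Rightarrow\mathcal N(0,1)$.
\end{example}

\subsection{The two-phase model}
Let $c=c_-$ for $x\ge0$ and $c=c_+$ for $x<0$, with constants $c_+>c_-$. The opposite arrangement is its mirror image. The rates do not depend on $n$, and $F=0$. Let $p_*\in(-1,0)$ solve $h_{p_*}(0)=2c_+/c_-$. Let $\chi_1$ and $\chi_4$ be independent GOE and GSE Tracy--Widom variables, normalised as in \cite{BBCS}.

\begin{theorem}[Two-phase fluctuations]\label{thm:two}\leavevmode
\begin{enumerate}
\item The current $J(t)=-z_0(t)$ across the discontinuity satisfies
\[
\frac{J(t)-c_-t/4}{2^{-4/3}(c_-t)^{1/3}}\Rightarrow-\chi_4\qquad\text{as }t\to\infty .
\]
\item Let $\bp=(s_1+s_2,\,p_*s_2)$ with $s_1,s_2>0$, and let $v_n=n\bp+O(1)$. Then $\Gamma(\bp)=2s_1/c_-+h(p_*)s_2/c_+$ and
\[
\frac{G_n(0,v_n)-n\Gamma(\bp)}{n^{1/3}}\Rightarrow\frac{2s_1^{1/3}}{c_-}\,\chi_4+\frac{(\vartheta(p_*)s_2/4)^{1/3}}{c_+}\,\chi_1 .
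\]
\end{enumerate}
\end{theorem}

\section{Estimates for the homogeneous model}\label{sec:hom}

Write $\tau(\pi)$ and $T(u,v)$ for weights and passage times when $c\equiv1$. An \emph{$r$-box} is a closed parallelogram with two sides on lines of constant time a distance $r$ apart. These sides have length a fixed constant times $r^{2/3}$, as in \cite[Section 4]{BGZ}. All slopes in (E1), (E2) and Lemma \ref{lem:unif} lie in a fixed compact subset of $(-1,1)$, and $r$ is large. The first two estimates below are \cite[Theorems 4.1 and 4.2(iii)]{BGZ}. The third is standard, and is derived in Appendix \ref{app}.
\begin{enumerate}
\item[(E1)] If the times of $u,v$ differ by $r$, then $\P(T(u,v)>\gamma(v-u)+yr^{1/3})\le Ce^{-\kappa y}$.
\item[(E2)] Given an $r$-box, the following has probability at least $1-Ce^{-\kappa y}$. Any two lattice points $u,v$ of the box, with $v$ at least $r/10$ later than $u$, are joined by a path $\pi$ inside the box with $\tau(\pi)\ge\gamma(v-u)-yr^{1/3}$.
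\item[(E3)] Given $\e,R>0$, almost surely for all large $n$, every path $\pi:u\to v$ in $[-Rn,Rn]^2$ has $\tau(\pi)\le\gamma(v-u)+\e|v-u|+n^{1/4}$.
\end{enumerate}

A \emph{window} consists of an origin $(o_1,o_2)\in\R^2$, a slope $p$ and a scale $r$. In a window, a path has rescaled position and centred weight
\[
\zeta(t)=\frac{\pi(o_1+rt)-o_2-prt}{r^{2/3}},\qquad m_p(\pi)=r^{-1/3}\Big(\tau(\pi)-\int h_p(\pi')\,ds\Big).
\]
The integral depends only on the endpoints. Dauvergne and Vir\'ag \cite{DV} proved the following.
\begin{enumerate}
\item[(E4)] Fix $p$ and let $r\to\infty$. As a function of the rescaled endpoints, $\max_\pi m_p(\pi)$ converges in law to $\cL_p(x,s;y,t):=\cL(\nu x,\vartheta s;\nu y,\vartheta t)$, uniformly on compact subsets of $\{s<t\}$.
\end{enumerate}

We write $\|\cdot\|_p$ for length in $\cL_p$, and $\omega=\nu^2/\vartheta=|h''(p)|/2$. We use these properties of the landscape from \cite[Section 10]{DOV}. It is independent over disjoint time intervals, translation invariant, and invariant under KPZ scaling. Its value $\cL(0,0;0,1)$ has the GUE Tracy--Widom law. For each $a\in\R$,
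\begin{equation}\label{eq:shear}
\cL_p(x+as,s;y+at,t)+\omega a^2(t-s)+2\omega a(y-x)\ \overset d=\ \cL_p(x,s;y,t)
\end{equation}
as processes. For $s<t$ in a bounded interval, almost surely with a random $C$,
\begin{equation}\label{eq:Lbound}
\Big|\cL_p(x,s;y,t)+\omega\frac{(x-y)^2}{t-s}\Big|\le C(t-s)^{1/4}(1+|x|+|y|).
\end{equation}
Scale invariance gives
\begin{equation}\label{eq:Hscale}
\cH(t,\phi)\overset d=a\,\cH(t/a^3,a^4\phi),\qquad a>0 .
\end{equation}

\begin{lemma}\label{lem:unif}
Fix $R$. In any window there is a random $K\ge1$ with $\P(K>y)\le Ce^{-\kappa y}$ such that every path in the time range $|t|\le R$ satisfies
\[
m_p(\pi)\le K+\|\zeta\|_\infty^{1/2}-\kappa(\osc\zeta)^2 .
\]
\end{lemma}

\begin{proof}
Let $L\ge R$ be a large constant. Tile $\{|t|\le R+L\}$ by boxes $B_k$, $k\in\Z$, of slope $p$, with $B_0$ containing the origin. Choose lattice points $u_k$ and $v_k$ at the initial and terminal ends of $B_k$. Suppose that a path in $|t|\le R$ joins $u\in B_k$ to $v\in B_l$. Then the slope from $u_k$ to $v_l$ is $p+O(R/L)$, and
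\[
T(u,v)\le T(u_k,v_l)-T(u_k,u)-T(v,v_l).
\]
Apply (E1) and \eqref{eq:concave} to the first term on the right, and (E2) to the others. Outside an event of probability $Ce^{-\kappa y}$, all such paths have $m_p\le C+y-\kappa(k-l)^2$. Take $y=y_0+\e(|k|+|l|)^{1/2}$ with $\e$ small, and sum the probabilities over $k,l$. Finally, cut a general path at a maximum and a minimum of $\zeta$, and add the bounds for the three pieces.
\end{proof}

By Skorokhod's theorem, every sequence of scales has a subsequence and a coupling along which (E4) holds almost surely and $K$ stays bounded. The next lemma refers to such a coupling.

\begin{lemma}\label{lem:paths}
Let the rescaled points $u_r,v_r$ converge to points with times $t_1<t_2$ in $(-R,R)$.
\begin{enumerate}
\item If $\pi_r:u_r\to v_r$ and $m_p(\pi_r)$ is bounded below, then $(\zeta_r)$ is precompact in the uniform norm. If $\zeta_r\to\zeta$, then $\limsup m_p(\pi_r)\le\|\zeta\|_p$.
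\item If $\zeta$ joins the limit points and $\|\zeta\|_p>-\infty$, then there are paths $\pi_r:u_r\to v_r$ with $\zeta_r\to\zeta$ and $m_p(\pi_r)\to\|\zeta\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lemma \ref{lem:unif} bounds $\|\zeta_r\|_\infty$, and then bounds $m_p$ from above on all subpaths. By additivity, $m_p$ is also bounded below on all subpaths. If equicontinuity failed, some subpaths would have endpoints converging to $(x,t)$ and $(y,t)$ with $x\ne y$. Extending them by geodesics to $(y,t+\e)$ shows that their centred weights are asymptotically at most $\cL_p(x,t;y,t+\e)-\cL_p(y,t;y,t+\e)$. By \eqref{eq:Lbound} this tends to $-\infty$ as $\e\to0$, a contradiction. The inequality follows by applying (E4) to each fixed partition.

(2) For a fixed partition, concatenate geodesics between lattice approximations of the points $(\zeta(t_k),t_k)$. The centred weight converges to a limit that is at least $\|\zeta\|_p$. Let the mesh tend to zero slowly with $r$. By (1) the resulting paths are precompact, and every limit point equals $\zeta$. The convergence of the weights also follows from (1).
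\end{proof}

\section{Central limit theorem along an interface}\label{sec:wall}

Fix a compact arc $x=g(s)$ of an interface, with $|g'|<1$ and slow side $\{x\ge g(s)\}$. All lattice paths in this section lie in the tube $|x/n-g(s/n)|\le\delta$, where $\delta$ is a small constant. Put $\ell=n^{3/4}$.

\subsection{Calibration and slab estimates}
Define
\[
P(s,x)=\int^s\frac{h(g'(r))}{c_-(r,g(r))}\,dr+h'(g'(s))\int_{g(s)}^x\frac{dy}{c_-(s,y)},\qquad \Psi=\partial_sP-\frac{h_{g'(s)}(0)}{c_-}.
\]
Direct differentiation shows that along any path $y$,
\begin{equation}\label{eq:calib}
\frac d{ds}P(s,y(s))=\frac{h_{g'}(y')}{c_-}+\Psi,\qquad\text{and}\qquad \Psi(s,g(s)+d)=F(s)\,d+O(d^2).
\end{equation}
In particular $\frac d{ds}P\ge\kappa$ in the tube. For $\pi:u\to v$ put
\[
\hW(\pi)=n^{-1/4}\big(W(\pi)-nP(v/n)+nP(u/n)\big).
\]
Define $W_-$ and $\hW_-$ in the same way, with $c_-$ in place of $c$ on both sides of the interface. Then $\hW\le\hW_-$, with equality for paths on the slow side.

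The \emph{offset} of a point $(s,x)$ is $n^{-1/2}(x-ng(s/n))$. We measure offsets by the cost
\[
U(f)=f\quad(f\ge0),\qquad U(f)=\min\{n^{1/4}|f|,\,n^{1/2}\}\quad(f<0).
\]
In the tube, for large $n$, we have $|f|\le\delta\,U(f)$ whenever $f<0$.

Fix $R$ and a time $s_*$ on the arc. Use the window with origin $(ns_*,ng(s_*))$, slope $p=g'(s_*)$ and scale $\ell$. For a path $\pi:u\to v$ in $|t|\le R$, let $f(t)$ be its offset and let $\psi(t)$ be the value of $n^{1/2}\Psi$ along it. The function $\zeta-f$ does not depend on the path and converges uniformly to $q(t)=\frac12g''(s_*)t^2$. We have the identity
\begin{equation}\label{eq:m}
m(\pi):=n^{-1/4}\Big(\tau(\pi)-\int h_{g'}(\pi')\,ds\Big)=m_p(\pi)+\int\beta_1\,dt+\int\beta_2\,df ,
\end{equation}
where $g'$ is evaluated at $s/n$ and
\[
\beta_1=n^{1/2}\big(h_p(g')-h(g')\big),\qquad\beta_2=n^{1/4}\big(h'(p)-h'(g')\big).
\]
Here $\beta_1\to\omega q'^2$ uniformly and $\beta_2\to2\omega q'$ in $C^1$. Integration by parts bounds the last integral in \eqref{eq:m} by $C\osc f$. So Lemma \ref{lem:unif} gives
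\begin{equation}\label{eq:mbound}
m(\pi)\le CB-\kappa(\osc f)^2,\qquad B:=K+\|f\|_\infty^{1/2}.
\end{equation}
By additivity, $|m|\le|m(\pi)|+CB$ on every initial subpath. Along $\pi$, the function $1/c_-$ has total variation $O(n^{-1/4})$. Therefore \eqref{eq:calib} and summation by parts give
\begin{equation}\label{eq:expand}
\hW_-(\pi)=\frac{1+O(n^{-1/4})}{c_-(v/n)}\,m(\pi)-\int\psi\,dt+O(n^{-1/4}B).
\end{equation}

Next we account for the fast side. Choose $\eta\in(0,\frac12)$ with $c_-/c_+\le1-\eta$. Suppose that $\pi$ has duration at least $\ell/2$, and let $b=\max f^-$. Then $\pi=\pi_1\pi_0\pi_2$, where $\pi_0$ lies on the fast side and has at least $\kappa n^{1/4}U(-b)-C$ steps. Since $W(\pi)\le W_-(\pi)-\eta W_-(\pi_0)$ and $\frac d{ds}P\ge\kappa$,
\[
\hW(\pi)\le(1-\eta)\hW_-(\pi)+\eta\hW_-(\pi_1)+\eta\hW_-(\pi_2)-\kappa U(-b)+C .
\]
Combined with \eqref{eq:mbound} and \eqref{eq:expand}, this gives
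\begin{equation}\label{eq:fast}
\hW(\pi)\le CB-\kappa\Big((\osc f)^2+U(-b)+\int\psi^+dt\Big)+\int\psi^-dt .
\end{equation}
The constants are uniform in $s_*$ and in small $\delta$.

A \emph{slab} is a time interval $[i,j]$ with integer ends and length in $[\ell/2,2\ell]$. The \emph{anchor} $w_i$ is the lattice point of time $i$ with the smallest nonnegative offset.

\begin{lemma}[Slab estimates]\label{lem:slab}
For each slab $[i,j]$ there is a random $K\ge1$, determined by the weights with times in $(i,j]$, such that $\P(K>y)\le Ce^{-\kappa y}$ and the following hold.
\begin{enumerate}
\item If $F>0$ on the arc, then for a constant $\kappa_0>0$ every path across the slab satisfies
\[
\hW(\pi)\le K-\kappa_0\big((\osc f)^2+\max U(f)\big).
\]
\item Every lattice point of time $i$ whose offset $f$ has $U(f)\le n^{1/10}$ is joined to $w_j$ by a path with $\hW\ge-K-CU(f)^2$. The same holds for paths from $w_i$ to points of time $j$.
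\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the least number $\ge1$ with these properties. We only have to bound its tail.

(1) If $F>0$ and $\delta$ is small, then $\psi^+\ge\kappa f^+$ and $\int\psi^-\le Cb\le C\delta\,U(-b)$. Also $\int f^+\ge\frac12(\max f^+-\osc f)$ and $\|f\|_\infty\le\max U(f)$. The claim follows from \eqref{eq:fast} once $\delta$ is small enough.

(2) Divide the slow side at time $i$ into segments numbered $k=0,1,\dots$, each as long as the side of a box spanning the first half of the slab. Let $L$ be a large constant. From segment $k$, draw a box whose edge nearest the interface gains offset $L$ by the middle of the slab. Draw a second box whose nearest edge runs from the end of that edge to $w_j$. The slope of the interface varies by $O(n^{-1/4})$ over the slab, so both boxes lie on the slow side if $L$ is large.

Apply (E2) to both boxes with $y=y_0+k$, for all $k\le Cn^{1/10}$. Outside an event of probability $Ce^{-\kappa y_0}$, each point of segment $k$ is joined to $w_j$ inside the boxes by a path with $m_p\ge-Cy_0-C(1+k)^2$. This path has $\|f\|_\infty\le C(1+k)$, so \eqref{eq:m} and \eqref{eq:expand} give the required bound.

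From a point with $f<0$, first take steps $(1,1)$ until the box with $k=0$ is reached. This takes at most $Cn^{1/4}U(f)+C$ steps. Weights are nonnegative, so these steps cost at most $CU(f)+C$. Paths from $w_i$ are treated symmetrically.
\end{proof}

\subsection{Almost additivity}
In this subsection $F>0$ on the arc. For $j-i\ge\ell/2$ define
\[
Y(i,j)=\max\{\hW(\pi):\ \pi:w_i\to w_j\}.
\]
These variables are independent for intervals with disjoint interiors. If $[i,j]$ is cut into slabs, Lemma \ref{lem:slab} shows that $|Y(i,j)|$ is at most the sum of their variables $K$.

\begin{lemma}[Gluing]\label{lem:glue}
Let $j-i\ge\ell/2$ and $k-j\ge\ell/2$. Then $D=Y(i,k)-Y(i,j)-Y(j,k)$ satisfies $D\ge0$ and $\E D^2\le C$.
\end{lemma}

\begin{proof}
Concatenation gives $D\ge0$. Cut $[i,j]$ and $[j,k]$ into slabs, and number the cutting times consecutively so that $j$ has number $0$. Let $K^*$ be the largest average of the variables $K$ over the slabs between cutting times $-a$ and $b$, for $a,b\ge1$. These variables are independent with exponential tails. Chernoff's bound and a sum over $a,b$ give $\P(K^*>y)\le Ce^{-\kappa y}$.

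Let $L=2/\kappa_0$, and suppose first that $LK^*\le n^{1/10}$. Let $f_r$ be the offset at cutting time $r$ of an optimal path for $Y(i,k)$. Let $a,b\ge1$ be minimal with $U(f_{-a})\le LK^*$ and $U(f_b)\le LK^*$. They exist because the path ends at anchors. Of the $a+b$ slabs between these times, at least $a+b-2$ have $\max U(f)>LK^*$. So this part of the path has
\[
\hW\le(a+b)K^*-2K^*(a+b-2).
\]
Replace it by a path that visits the anchor at every cutting time strictly between $-a$ and $b$. By Lemma \ref{lem:slab}(2), this can be done with
\[
\hW\ge-(a+b)K^*-2C(LK^*)^2 .
\]
The new path visits $w_j$. Subtracting the two bounds, we get
\begin{equation}\label{eq:Dbound}
D\le C(K^*)^2 .
\end{equation}
If $LK^*>n^{1/10}$, we use that there are $O(n^{1/4})$ slabs. Then $D\le Cn^{1/4}K^*\le C(K^*)^4$.
\end{proof}

\begin{corollary}\label{cor:blocks}
Cut $[i,j]$ into $N$ intervals of length at least $\ell/2$, and let $S$ be the sum of their variables $Y$. Then
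\[
0\le\E\big(Y(i,j)-S\big)\le CN,\qquad\Var\big(Y(i,j)-S\big)\le CN .
\]
\end{corollary}

\begin{proof}
Merge neighbouring intervals in pairs, and repeat until one interval is left. This writes $Y(i,j)-S$ as a sum of $N-1$ errors of the type in Lemma \ref{lem:glue}. Round $r$ produces at most $2^{1-r}N$ errors. They belong to disjoint intervals, so they are independent. Hence the standard deviation of the total is at most $C\sum_r(2^{-r}N)^{1/2}$.
\end{proof}

The same replacement argument controls the effect of moving the endpoints.

\begin{lemma}\label{lem:ends}
Fix $s_0<s_1$ on the arc and put $i=\lfloor ns_0\rfloor$, $j=\lfloor ns_1\rfloor$. The following holds w.h.p.\ for all lattice points $u,v$ of the tube whose times $i',j'$ are within $(j-i)/4$ of $i,j$. Let $f_u,f_v$ be their offsets and let
\[
\mathcal E=(\log n)^5\Big(1+\frac{|i-i'|+|j-j'|}{\ell}\Big).
\]
\begin{enumerate}
\item Every $\pi:u\to v$ has $\hW(\pi)\le Y(i,j)-\kappa(|f_u|^{3/2}+|f_v|^{3/2})+\mathcal E$.
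\item If $U(f_u),U(f_v)\le n^{1/10}$, then some $\pi:u\to v$ has $\hW(\pi)\ge Y(i,j)-C(U(f_u)^2+U(f_v)^2)-\mathcal E$.
\end{enumerate}
\end{lemma}

\begin{proof}
W.h.p.\ all slabs have $K\le K_0:=(\log n)^2$. Compare $[i,j]$ and $[i',j']$ with their intersection shortened by $\lceil\ell\rceil$ at both ends. By \eqref{eq:Dbound}, the three variables $Y$ differ by $o(\mathcal E)$. Part (2) now follows from Lemma \ref{lem:slab}(2).

For (1), cut $[i',j']$ into slabs. Call an interior cutting time \emph{low} if $\pi$ has $U(f)\le4K_0/\kappa_0$ there. Replace the part of $\pi$ before the first low time by a path from $w_{i'}$ through the anchors. Do the same after the last low time. If no time is low, replace all of $\pi$.

Let $N$ be the number of replaced slabs, and let $Q$ be the sum over them of $(\osc f)^2+\max U(f)$. Then $\kappa_0Q\ge4K_0(N-2)$. By Lemma \ref{lem:slab},
\[
Y(i',j')-\hW(\pi)\ge\kappa_0Q-2K_0N-CK_0^2\ge\tfrac12\kappa_0Q-CK_0^2 .
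\]
It remains to show that $Q\ge\kappa|f_u|^{3/2}$ when $|f_u|>8K_0/\kappa_0$, and likewise for $v$. If $|f|$ first falls to $|f_u|/2$ in slab number $r$, then the first $r$ slabs are replaced, and
\[
Q\ge\frac{r|f_u|}2+\frac{f_u^2}{4r}\ge\kappa|f_u|^{3/2}.
\]
If it never does, all slabs are replaced. Then $Q\ge\kappa n^{1/4}|f_u|\ge\kappa|f_u|^{3/2}$, because $|f_u|\le n^{1/2}$.
\end{proof}

\subsection{The local limit}
The next result does not require $F>0$.

\begin{proposition}\label{prop:local}
Fix $s_*$. Let $i_n,j_n=ns_*+O(\ell)$ with $(j_n-i_n)/\ell\to R\ge1$. Then
\[
Y(i_n,j_n)\Rightarrow c_-^{-1}\,\cH(\vartheta R,\phi),
\]
with $c_-$, $\vartheta$ and $\phi$ evaluated at $s_*$. The limit is finite, and it is unchanged if paths are restricted to the slow side.
\end{proposition}

\begin{proof}
Use the window at $s_*$. Passing to a subsequence, assume that the rescaled times $i_n,j_n$ converge to $t_1,t_2$. Assume also the coupling of Lemma \ref{lem:paths}, with the relevant slab variables $K$ bounded as well. For a continuous path $\zeta$ on a subinterval of $[t_1,t_2]$, define
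\[
\Phi(\zeta)=\frac1{c_-}\Big(\|\zeta\|_p+\omega\int q'^2dt+2\omega\int q'\,d(\zeta-q)\Big)-F\int(\zeta-q)\,dt .
\]
By \eqref{eq:m} and \eqref{eq:expand}, the conclusions of Lemma \ref{lem:paths} about weights hold with $\hW_-$ and $\Phi$ in place of $m_p$ and $\|\cdot\|_p$.

\emph{Step 1: straightening the wall.} For a signed measure $\mu$ on an interval $A$, put
\[
Z_A(\mu)=\sup_{f\in\cF A}\Big\{\frac{\|f\|_p}{c_-}-\int f\,d\mu\Big\}.
\]
A change of variables shows that $Z:=Z_{[t_1,t_2]}(F\,dt)$ has the law of $c_-^{-1}\cH(\vartheta R,\phi)$. By \eqref{eq:Lbound}, applied to partitions into three intervals, the paths in $\cF A$ with $\|f\|_p\ge-L(1+\|f\|_\infty)$ are uniformly bounded and uniformly H\"older, for each $L$. So $Z_A(\mu)$ is continuous under weak convergence of measures with bounded total variation. By scale invariance, its law is also continuous when the interval varies.

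Let $q_\e$ be piecewise linear on intervals $A_\e\to[t_1,t_2]$. Suppose that $q_\e-q$ and $q_\e'-q'$ tend to $0$ uniformly, and that $q_\e'$ has bounded total variation. For $f\in\cF A_\e$ put
\[
N_\e(f)=\|f+q_\e\|_p+\omega\int q_\e'^2dt+2\omega\int q_\e'\,df .
\]
Apply \eqref{eq:shear} on each interval where $q_\e$ is linear, and use independence. This shows that $N_\e$ has the same law as $\|\cdot\|_p$, jointly over all $f$. Integration by parts gives
\[
\Phi(f+q_\e)=\frac{N_\e(f)}{c_-}-\int f\,d\mu_\e+o(1),\qquad d\mu_\e=F\,dt+\frac{2\omega}{c_-}\,d(q'-q_\e'),
\]
where the $o(1)$ is deterministic and does not depend on $f$. Since $\mu_\e\to F\,dt$ weakly,
\begin{equation}\label{eq:straight}
\sup_{f\in\cF A_\e}\Phi(f+q_\e)\Rightarrow Z\qquad\text{as }\e\to0 .
\end{equation}

\emph{Step 2: upper bound.} By Lemma \ref{lem:slab}(2), $Y(i_n,j_n)$ is bounded below. An optimal path starts at an anchor, and $|\psi|\le C|f|$. So \eqref{eq:fast} shows that its offset is bounded and that $\max f^-\to0$. By \eqref{eq:m} and \eqref{eq:expand}, its weight $m_p$ is bounded below. Lemma \ref{lem:paths}(1) gives
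\[
\limsup Y(i_n,j_n)\le\sup_{f\in\cF[t_1,t_2]}\Phi(f+q).
\]
Choose $q_\e\le q$ on $A_\e=[t_1,t_2]$, equal to $q$ at both ends. Use chords if $q$ is concave and tangents if it is convex. The supremum can only increase when $q_\e$ replaces $q$ in the argument of $\Phi$. By \eqref{eq:straight}, every limit law of $Y(i_n,j_n)$ is stochastically at most $Z$. In particular $Z>-\infty$, while $Z<\infty$ by \eqref{eq:Lbound}.

\emph{Step 3: lower bound.} Now choose $A_\e=[t_1+\e,t_2-\e]$ and $q+\e^{2/3}\le q_\e\le q+2\e^{2/3}$. For $f\in\cF A_\e$, the lattice paths that approximate $f+q_\e$ in Lemma \ref{lem:paths}(2) eventually lie on the slow side. Their endpoints can be chosen deterministically. Join these endpoints to $w_{i_n}$ and $w_{j_n}$ inside $\e\ell$-boxes whose nearest edges issue from the anchors. In rescaled units, these edges leave the interface with slope at least $\e^{-1/3}-C$. So for small $\e$ the boxes lie on the slow side.

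By (E2), \eqref{eq:m} and \eqref{eq:expand}, the two connections cost $O(\e^{1/3})$ in probability, uniformly for large $n$. Letting $n\to\infty$ and then $\e\to0$, \eqref{eq:straight} shows that every limit law of the maximum over slow-side paths is stochastically at least $Z$.
\end{proof}

\begin{corollary}\label{cor:gse}
We have $\cH(1,0)\overset d=\chi_4$. In the two-phase model, as $i\to\infty$ through even integers,
\[
\frac{c_-G(0,(i,0))-2i}{2i^{1/3}}\Rightarrow\chi_4 .
\]
\end{corollary}

\begin{proof}
The two-phase model does not depend on $n$, and $\vartheta(0)=8$. Apply Proposition \ref{prop:local} with $n=\lfloor i^{4/3}\rfloor$, and use \eqref{eq:Hscale}. The ratio converges to $\cH(1,0)$, whether or not paths are restricted to $x\ge0$. The restricted model is half-space exponential LPP with diagonal rate $1$. For it, \cite[Theorem 1.4]{BBCS} states that the passage time to $(N,N)$, minus $4N$ and divided by $2^{4/3}N^{1/3}$, converges to $\chi_4$. Take $N=i/2$.
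\end{proof}

\subsection{Summation over blocks}

\begin{proof}[Proof of Proposition \ref{prop:const}]
Take $g=0$ and $c_-=1+8x$, so that $\vartheta=8$ and $\phi=1$. Write $\cH(t)=\cH(t,1)$. For $t\ge8$, Proposition \ref{prop:local} gives $Y(0,\lfloor t\ell/8\rfloor)\Rightarrow\cH(t)$, and all moments converge by Lemma \ref{lem:slab}. So Corollary \ref{cor:blocks} passes to the limit. If $t=t_1+\dots+t_N$ with all $t_k\ge8$, then
\[
0\le\E\cH(t)-\sum_k\E\cH(t_k)\le CN,\qquad\Big|\sqrt{\Var\cH(t)}-\Big(\sum_k\Var\cH(t_k)\Big)^{1/2}\Big|\le C\sqrt N .
\]
Take all $t_k$ equal to $R$ except the last, which lies in $[R,2R]$, and let $t\to\infty$. All limit points of $\E\cH(t)/t$ lie within $C/R$ of $\E\cH(R)/R$. All limit points of $(\Var\cH(t)/t)^{1/2}$ lie within $CR^{-1/2}$ of $(\Var\cH(R)/R)^{1/2}$. Hence both limits exist and are finite.

The same argument gives $\E\cH(R)\ge-\lambda R-C$. On the other hand $\E\cH(R)\le\E\cL(0,0;0,R)\to-\infty$, because the GUE Tracy--Widom law has negative mean. So $\lambda>0$.

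To see that $\sigma>0$, let $Y$ be the variable of $N$ consecutive slabs of length $\lfloor\ell\rfloor$. Let $Y_k$ be that of slab $k$, and let $\mathcal G_k$ be the $\sigma$-field of its weights. Then $Y\ge Y_{<k}+Y_k+Y_{>k}$, where the outer terms belong to the earlier and later slabs and are independent of $\mathcal G_k$. By Lemma \ref{lem:glue}, the means of the two sides differ by at most $C$. Hence $\E[Y\mid\mathcal G_k]-\E Y\ge Y_k-C$. The $\mathcal G_k$ are independent, so Bessel's inequality gives
\[
\Var Y\ge\sum_k\Var\E[Y\mid\mathcal G_k]\ge\sum_k\E\,(Y_k-C)_+^2 .
\]
Letting $n\to\infty$ and then $N\to\infty$, we get $8\sigma^2\ge\E(\cH(8)-C)_+^2$.

It remains to show that $\cH(8)$ is unbounded above. By concatenation and \eqref{eq:Hscale}, it dominates a sum of $N$ independent copies of $(8/N)^{1/3}\cH(1,(8/N)^{4/3})$. As $N\to\infty$, the second factor converges in law to $\cH(1,0)\overset d=\chi_4$. So for large $N$ it exceeds $1$ with positive probability. Then $\P(\cH(8)>2N^{2/3})>0$.
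\end{proof}

\begin{proposition}\label{prop:clt}
Let $F>0$ on $[s_0,s_1]$, and let $Y_n=Y(\lfloor ns_0\rfloor,\lfloor ns_1\rfloor)$. With $M$ and $\Sigma$ given by \eqref{eq:MS} for this arc,
\[
n^{-1/4}\,\E Y_n\to-M,\qquad n^{-1/8}(Y_n-\E Y_n)\Rightarrow\mathcal N(0,\Sigma^2).
\]
\end{proposition}

\begin{proof}
Fix $R\ge1$. Cut the time interval into blocks of length $\lfloor R\ell\rfloor$, the last being at most twice as long. Let $S_{n,R}$ be the sum of their variables $Y$. The summands are independent and have bounded fourth moments. Apply Proposition \ref{prop:local} to the block containing $ns$, and use dominated convergence in $s$. This gives
\[
\frac{\E S_{n,R}}{n^{1/4}}\to\int_{s_0}^{s_1}\frac{\E\cH(\vartheta R,\phi)}{R\,c_-}\,ds,\qquad
\frac{\Var S_{n,R}}{n^{1/4}}\to\Sigma_R^2:=\int_{s_0}^{s_1}\frac{\Var\cH(\vartheta R,\phi)}{R\,c_-^2}\,ds .
\]
By Lyapunov's theorem, $n^{-1/8}(S_{n,R}-\E S_{n,R})\Rightarrow\mathcal N(0,\Sigma_R^2)$.

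By \eqref{eq:Hscale}, $\cH(\vartheta R,\phi)\overset d=\phi^{-1/4}\cH(\phi^{3/4}\vartheta R,1)$. So Proposition \ref{prop:const} shows that the two integrals tend to $-M$ and $\Sigma^2$ as $R\to\infty$. By Corollary \ref{cor:blocks}, the mean and the variance of $Y_n-S_{n,R}$ lie in $[0,Cn^{1/4}/R]$, with $C$ independent of $R$. Let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Fluctuations for a general maximiser}\label{sec:global}

\subsection{Free arcs}
In this subsection $c$ is smooth. Near an interface, it stands for the smooth extension $c_\pm$ from the side that contains the arc. A free arc is an extremal of $I$, that is, it solves the Euler--Lagrange equation. A short enough piece of it has no conjugate points. So any points $\mathbf u,\mathbf v$ near the ends of the piece are joined by a nearby extremal that depends smoothly on them. Let $\Lambda(\mathbf u,\mathbf v)$ be its value of $I$. The differential of $\Lambda$ in $\mathbf v$ is $(h_p(0)\,ds+h'(p)\,dx)/c$, with $p$ and $c$ taken at $\mathbf v$. The differential in $\mathbf u$ is minus the same expression at $\mathbf u$.

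\begin{lemma}\label{lem:free}
If the piece is short enough, the following hold for every $\e>0$.
\begin{enumerate}
\item W.h.p., $G_n(u,v)\le n\Lambda(u/n,v/n)+n^{1/3+\e}$ for all $u,v$ with $u/n$ and $v/n$ near the ends of the piece.
\item Take a deterministic subarc $y_n$ of one of these extremals, of duration $r/n$, where $r=r_n\to\infty$. Let $u_n,v_n$ be within $O(1)$ of the ends of its dilation by $n$. W.h.p.\ there is a path from $u_n$ to $v_n$ with weight at least $nI(y_n)-r^{1/3+\e}$ that stays within $r^{2/3+\e}$ of the dilated subarc.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ be the extremal from $u/n$ to $v/n$ in (1), or the subarc in (2). Let $r/n\le\delta_0$ be its duration. Write it as $(u_1(s),u_2(s))$ in corner growth coordinates, where the Lagrangian is $(\sqrt{u_1'}+\sqrt{u_2'})^2/c$. Both coordinates increase strictly, so we can define functions $a,b$ by
\[
a(u_1(s))=\frac{c\,\sqrt{u_1'}}{\sqrt{u_1'}+\sqrt{u_2'}},\qquad b(u_2(s))=\frac{c\,\sqrt{u_2'}}{\sqrt{u_1'}+\sqrt{u_2'}} .
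\]
On the extremal, $a+b=c$ and $u_1'/a^2=u_2'/b^2$. Also $I(y)=\int du_1/a+\int du_2/b$. The momenta are $1/a$ and $1/b$, so the Euler--Lagrange equations become $a'=\partial_{u_1}c$ and $b'=\partial_{u_2}c$.

Let $X=\int^{u_1}a^{-2}-\int^{u_2}b^{-2}$, with the integrals taken from the initial point. This function vanishes on the extremal, and $|X|$ is comparable to the distance from it. The function $c-a-b$ vanishes on the extremal together with its gradient, so
\begin{equation}\label{eq:osc}
|c-a-b|\le CX^2
\end{equation}
on the rectangle spanned by the endpoints. All constants here are uniform over the extremals considered.

Let $W^{a,b}$ denote weights with speed function $a+b$. For $w$ in the rectangle, let $\mu_1$ and $\mu_2$ be the functions $\mu$ of Lemma \ref{lem:solv} for the rectangles from $u$ to $w$ and from $w$ to $v$. Put $D_w=nX(w/n)$. Taylor's formula gives
\[
\mu_1(z)+\mu_2(-z)=nI(y)-2zD_w+O(1+rz^2).
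\]
Take $z=\kappa D_w/r$ with $\kappa$ small, and apply Lemma \ref{lem:solv}(1) for every $w$. Outside an event whose probability is smaller than any power of $1/r$, each path $\pi:u\to v$ satisfies
\begin{equation}\label{eq:ref}
W^{a,b}(\pi)\le nI(y)-\kappa D^2/r+r^{1/3+\e/2},\qquad D=\max_{w\in\pi}|D_w| .
\end{equation}
On this event, \eqref{eq:osc} gives
\[
|W(\pi)-W^{a,b}(\pi)|\le C(D/n)^2r\le C\delta_0^2D^2/r .
\]
Choose $\delta_0$ with $C\delta_0^2\le\kappa$. Part (1) follows by a union bound over $u,v$.

For (2), let $\pi$ be the geodesic for $W^{a,b}$. By Lemma \ref{lem:solv}(2), $W^{a,b}(\pi)\ge nI(y)-r^{1/3+\e/2}$ w.h.p. Then \eqref{eq:ref} gives $D^2\le Cr^{4/3+\e/2}$, and both claims follow.
\end{proof}

\subsection{Assembling the arcs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Extend each gliding arc slightly, keeping $F>0$, so that Section \ref{sec:wall} applies near its ends. Let $\mathcal Y_n$ be the sum, over the original gliding arcs, of the variables $Y_n$ of Proposition \ref{prop:clt}. We show that w.h.p.
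\begin{equation}\label{eq:goal}
-n^{0.37}\le\overline G_n-n^{1/4}\mathcal Y_n\le Cn^{1/3+\e},
\end{equation}
and that the lower bound improves to $-Cn^{1/3+\e}$ if there is no gliding arc. This gives part (2). Different gliding arcs occupy disjoint time intervals, so the terms of $\mathcal Y_n$ are independent. Since $0.37<3/8$, part (1) follows from Proposition \ref{prop:clt}, with $M_n=-n^{-1/4}\E\mathcal Y_n$.

\emph{Step 1: a finite-dimensional problem.} Cut each free arc into at least two pieces, short enough for Lemma \ref{lem:free}. Together with the gliding arcs, this gives pieces with ends $0=\bp_0,\dots,\bp_m=\bp$. Let $\Lambda_k$ be the function $\Lambda$ of piece $k$ if it is free. If it is gliding, let $\Lambda_k(\mathbf u,\mathbf v)=P(\mathbf v)-P(\mathbf u)$. Put
\[
\cJ(\bq)=\sum_{k=1}^m\Lambda_k(\bq_{k-1},\bq_k),\qquad\bq_0=0,\qquad\theta=\max_k|\bq_k-\bp_k| .
\]
At a refraction or a corner, $\bq_k$ varies on the interface. For the other $k<m$ it varies on the line of constant time through $\bp_k$. Write $d_k$ for its displacement when $\bp_k$ is a grazing junction. We claim that for small $\theta$,
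\begin{equation}\label{eq:J}
\cJ(\bq)\le\Gamma(\bp)+\xi(\bq_m-\bp)-\kappa\theta^2+C\Big(|\bq_m-\bp|^2+\sum d_k^2\Big).
\end{equation}

Suppose first that $\bq_m=\bp$ and all $d_k=0$. Join the $\bq_k$ by extremals and interface arcs. By transversality, the extremals stay on their own sides near refractions and corners. At a grazing junction, \eqref{eq:force} and the Euler--Lagrange equation show that the free arc has
\begin{equation}\label{eq:graze}
y^{*\prime\prime}-g''=c_-F/|h''|>0 .
\end{equation}
So the perturbed extremal enters the fast side only for a time $O(\theta)$, at relative slope $O(\theta)$. Replace that part by the interface. By \eqref{eq:calib}, the resulting path $y$ has $I(y)=\cJ(\bq)+O(\theta^3)$. Transversality also gives $\|y-y^*\|_\infty\ge\kappa\theta$. Thus Assumption \ref{ass}(1) proves \eqref{eq:J} in this case.

At the unperturbed points, $\partial\cJ/\partial d_k=0$, because the two adjacent pieces have the same momentum $h'(g')/c_-$. The differential of $\cJ$ in $\bq_m$ is $\xi$. The general case of \eqref{eq:J} follows from Taylor's formula and Young's inequality.

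\emph{Step 2: lower bound.} We build a path piece by piece, using Lemma \ref{lem:free}(2) with small $\e$ on free pieces and Lemma \ref{lem:ends}(2) on gliding arcs. If the last piece is free, we use the extremal that ends at $v_n/n$. Moving the final point from $\bp$ to $v_n/n$ changes $n\Lambda_m$ by $\xi(v_n-n\bp)+O(1)$. We must keep the free paths on the correct side of each interface.

Near a refraction or a corner, subdivide the free piece at lattice time distances $n^{0.7}$, $n^{0.48}$ and $n^{1/3}$ from the junction. On the three resulting parts, the distance to the interface is at least of order $n^{0.7}$, $n^{0.48}$ and $n^{1/3}$. The paths deviate by at most $n^{2/3+\e}$, $n^{0.467+\e}$ and $n^{0.32+\e}$, so they do not cross it. The remaining stretch costs $O(n^{1/3})$, since weights are nonnegative.

Near a grazing junction, subdivide at time distances $n^{0.835}$ and $n^{0.779}$. By \eqref{eq:graze}, the two resulting parts are at distance at least of order $n^{0.67}$ and $n^{0.558}$ from the interface. The paths deviate by at most $n^{2/3+\e}$ and $n^{0.557+\e}$, so they stay on the slow side. The second subdivision point has offset $O(n^{0.058})$, and we use it as an endpoint in Lemma \ref{lem:ends}(2). This costs $O(n^{1/4+0.116})=O(n^{0.366})$. On the omitted stretch of the free arc, \eqref{eq:calib} shows that $nI$ and the increment of $nP$ differ by $O(n\cdot n^{-3\cdot0.221})=O(n^{0.337})$. This proves both lower bounds.

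\emph{Step 3: localisation.} Almost surely, if rescaled lattice paths $\pi_n$ converge uniformly to $y$, then $\limsup W(\pi_n)/n\le I(y)$. To see this, fix a partition of time. By (E3), the left side is at most $\sum_k\gamma(\Delta_ks,\Delta_ky)\sup(1/c)$, where the supremum is over a small neighbourhood of the $k$th piece of $y$. Now refine the partition, and use the upper semicontinuity of $1/c$, the almost everywhere differentiability of $y$, and Fatou's lemma.

By Step 2, $G_n(0,v_n)\ge n\Gamma(\bp)-o(n)$ w.h.p. So the Arzel\`a--Ascoli theorem and Assumption \ref{ass}(1) show that, for every $\delta'>0$, the geodesic stays within $\delta'n$ of the dilated maximiser w.h.p.

\emph{Step 4: upper bound.} Take $\delta'$ small and cut the geodesic near each $n\bp_k$. At subdivision points and grazing junctions, cut at the prescribed time. At a corner, cut at the first nearby visit to the slow side if the free arc comes first, and at the last such visit otherwise.

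At a refraction, let $n\bq_k'$ and $n\bq_k$ be the first and last nearby points where the geodesic meets the interface. The part between them has weight at most
\begin{equation}\label{eq:bridge}
n\Lambda_k(\bq_{k-1},\bq_k)-n\Lambda_k(\bq_{k-1},\bq_k')+Cn^{1/4}.
\end{equation}
This is clear from (E3) if the part has fewer than $n^{1/4}$ steps. Otherwise its direction is close to the tangent of the interface, which must then have the form $(1,q)$ with $|q|\le1$. Let $p_1,p_2$ be the slopes of the two arcs at the junction, and $c_1,c_2$ their speeds. By \eqref{eq:J}, $\cJ$ is stationary along the interface, so $h_{p_1}(q)/c_1=h_{p_2}(q)/c_2$. This common value is the derivative of $\Lambda_k$ in the direction $(1,q)$. By transversality and \eqref{eq:concave}, it strictly exceeds $h(q)/\min(c_1,c_2)$. So (E3) gives \eqref{eq:bridge}.

On each free piece of the geodesic, $c$ is at least the smooth extension used to define $\Lambda_k$, except possibly at an end vertex. By (E3), single vertices contribute $O(n^{1/4})$. Apply Lemma \ref{lem:free}(1) to the free pieces and Lemma \ref{lem:ends}(1) to the gliding ones, and add \eqref{eq:bridge}. Rounding the cutting points changes $n\cJ$ by $O(1)$. We obtain
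\[
G_n(0,v_n)\le n\cJ(\bq)+n^{1/4}\mathcal Y_n-\kappa n\sum|d_k|^{3/2}+C\theta\,n^{1/2}(\log n)^5+Cn^{1/3+\e}.
\]
Now insert \eqref{eq:J}. The $d_k$ are small, so $\kappa|d_k|^{3/2}\ge Cd_k^2$. Also $n|\bq_m-\bp|^2=O(1)$, and $C\theta n^{1/2}(\log n)^5-\kappa n\theta^2\le C(\log n)^{10}$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tasep}]
For $r\in\R$ let
\[
j_n=\lfloor ny+\mathsf jM_nn^{1/2}+rn^{3/8}\rfloor,\qquad v_n=(\lfloor nx\rfloor+2j_n,\lfloor nx\rfloor).
\]
Then $\xi(v_n-n\bp)=M_nn^{1/2}+rn^{3/8}/\mathsf j+O(1)$. By \eqref{eq:coupling} and Theorem \ref{thm:main}, the probability that $-z^n_{\lfloor nx\rfloor}(nt)>j_n$ tends to $\P(\mathcal N(0,\Sigma^2)\le-r/\mathsf j)$.
\end{proof}

\section{Fluctuations in the absence of a force}\label{sec:two}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Part (1) follows from Corollary \ref{cor:gse} and \eqref{eq:coupling}.

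For (2), split a macroscopic path at its last zero. Apply \eqref{eq:concave} with $p=0$ before that time and with $p=p_*$ after it. By the definition of $p_*$, the resulting bound does not depend on the splitting time. It is attained at time $s_1$, which gives the formula for $\Gamma(\bp)$.

For even $i$ put
\[
A(i)=G(0,(i,0))-\frac{2i}{c_-},\qquad B(i)=\frac{2i}{c_-}+\frac{T((i,0),v_n)}{c_+}-n\Gamma(\bp).
\]
Splitting the geodesic at its last zero gives
\begin{equation}\label{eq:split}
G(0,v_n)-n\Gamma(\bp)\le\max_i\,\big(A(i)+B(i)\big).
\end{equation}
Use the window with origin $(ns_1,0)$, slope $p_*$ and scale $n$. Then $c_+B(i)=n^{1/3}\max m_{p_*}+O(1)$, where the maximum is over paths from $(i,0)$ to $v_n$. The point $(i,0)$ has rescaled position $|p_*|(i-ns_1)n^{-2/3}$. Apply Lemma \ref{lem:unif} in this window, and in the window with origin $0$ and slope $0$. We get a tight sequence $K_n$ such that for all $i$,
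\begin{equation}\label{eq:AB}
A(i)\le K_nn^{1/3},\qquad B(i)\le K_nn^{1/3}-\kappa(i-ns_1)^2/n .
\end{equation}

Let $\mathcal I=\{i:|i-ns_1|\le n^{3/4}/2\}$. By (E4) and \eqref{eq:AB}, the maximum of $B$ is attained within $O(n^{2/3})$ of $ns_1$ in probability, and
\[
n^{-1/3}\max_{\mathcal I}B\Rightarrow c_+^{-1}\max_y\cL\big(y,0;0,\vartheta(p_*)s_2\big)\overset d=c_+^{-1}\big(\vartheta(p_*)s_2/4\big)^{1/3}\chi_1 .
\]
Here we used that the maximum of the parabolic Airy process has the law of $4^{-1/3}\chi_1$ \cite{Joh03,CQR}.

Let $i_\pm$ be even integers within $O(1)$ of $ns_1\pm n^{3/4}$. Apply (E2) to a box on the slow side with one edge on the interface from $i_-$ to $i_+$. W.h.p.,
\[
A(i_-)-n^{0.3}\le A(i)\le A(i_+)+n^{0.3}\qquad\text{for all }i\in\mathcal I .
\]
By Corollary \ref{cor:gse}, $n^{-1/3}A(i_-)$ and $n^{-1/3}A(i_+)$ both converge in law to $2s_1^{1/3}\chi_4/c_-$. They are ordered up to $o(1)$ and have the same limit law, so their difference tends to $0$ in probability. Hence $A(i)=A(i_-)+o(n^{1/3})$ uniformly on $\mathcal I$, in probability. With \eqref{eq:AB}, the right side of \eqref{eq:split} equals
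\[
A(i_-)+\max_{\mathcal I}B+o(n^{1/3})
\]
in probability. The first two terms are independent and have the stated limits.

For the matching lower bound, let $i$ maximise $B$. Let $i'\ge i$ be the last zero of the homogeneous geodesic from $(i,0)$ to $v_n$. After $i'$ this path lies on the fast side, so $G(0,v_n)-n\Gamma(\bp)\ge A(i')+B(i')$. Since $c_+>c_-$, (E3) gives $B(i')\ge B(i)-Cn^{1/4}$. Then $i'\in\mathcal I$ w.h.p.\ by \eqref{eq:AB}, which completes the proof.
\end{proof}

\appendix
\section{Estimates for the solvable inhomogeneous model}\label{app}

\begin{lemma}\label{lem:solv}
Fix $\alpha\in(0,1)$, and let $a_1,\dots,a_k,b_1,\dots,b_l\in[\alpha,1/\alpha]$. Let $G^{a,b}$ be the passage time across a $k\times l$ rectangle with independent exponential weights of rates $a_i+b_j$. Put $N=k+l$ and
\[
\mu(z)=\sum_i\frac1{a_i+z}+\sum_j\frac1{b_j-z}.
\]
\begin{enumerate}
\item For real $|z|\le\alpha/2$ and $y\ge0$, $\ \P\big(G^{a,b}>\mu(z)+yN^{1/3}\big)\le Ce^{-\kappa y}$.
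\item If $N\to\infty$ and $\mu'(0)=O(1)$, then $(G^{a,b}-\mu(0))/(\mu''(0)/2)^{1/3}$ converges to the GUE Tracy--Widom law.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E(z)=\prod_i(1+z/a_i)\big/\prod_j(1-z/b_j)$, so that $(\log E)'=\mu$. By Borodin and P\'ech\'e \cite[Section 2 and Theorem 3]{BP}, $G^{a,b}$ has the law of the largest point of the determinantal process on $(0,\infty)$ with kernel
\[
\mathsf K(r,r')=\frac1{(2\pi\mathrm i)^2}\oint\!\!\oint\frac{E(z)e^{-zr}}{E(w)e^{-wr'}}\,\frac{dz\,dw}{w-z}.
\]
The contours are disjoint and not nested. The $z$ contour surrounds the $b_j$, and the $w$ contour surrounds the $-a_i$. Since $r,r'>0$, we may open them into the wedges $z_2+e^{\pm\mathrm i\pi/4}\R_+$ and $z_1-e^{\pm\mathrm i\pi/4}\R_+$, for any $-\frac34\alpha\le z_1<z_2\le\frac34\alpha$.

Write $\pm\log(1\pm\eta)=\eta\mp\eta^2/2+R_\pm(\eta)$, where $R_\pm(\eta)=\int_0^\eta\frac{t^2}{1\pm t}\,dt$. On both rays $\eta=\rho e^{\mathrm i\pi/4}$ and $\eta=\rho e^{-\mathrm i\pi/4}$,
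\[
\operatorname{Re}\eta^2=0,\qquad\frac d{d\rho}\operatorname{Re}R_\pm(\eta)=-\frac{\rho^2}{\sqrt2\,|1\pm\eta|^2}.
\]
Also $R_\pm(-\eta)=-R_\mp(\eta)$. Apply this to each factor of $E$. For real $|z_0|\le\frac34\alpha$ and $\eta$ on these rays,
\begin{equation}\label{eq:descent}
\max\Big\{\Big|\frac{E(z_0+\eta)}{E(z_0)}\Big|,\Big|\frac{E(z_0)}{E(z_0-\eta)}\Big|\Big\}\le\exp\big(\mu(z_0)\operatorname{Re}\eta-\kappa N\min(\rho,\rho^3)\big).
\end{equation}

(1) For bounded $N$ the claim is trivial. Otherwise take $z_2-z_1=N^{-1/3}$. Put $z_1=z$ if $\mu'(z)\le0$, and $z_2=z$ if $\mu'(z)>0$. Since $\mu''\le CN$, we have $\mu\le\mu(z)+C_0N^{1/3}$ on $[z_1,z_2]$. Let $r=\mu(z)+yN^{1/3}$ with $y\ge C_0$. By \eqref{eq:descent},
\begin{align*}
\P(G^{a,b}>r)&\le\int_r^\infty\mathsf K(r',r')\,dr'\\
&\le CN^{2/3}\exp\Big(-\int_{z_1}^{z_2}(r-\mu)\Big)\Big(\int_0^\infty e^{-\kappa N\min(\rho,\rho^3)}d\rho\Big)^2\le Ce^{C_0-y}.
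\end{align*}

(2) Let $\theta=(\mu''(0)/2)^{1/3}$, which is of order $N^{1/3}$. Take $z_2=-z_1=1/\theta$, $r=\mu(0)+\theta y$ and $r'=\mu(0)+\theta y'$. With $z=Z/\theta$, we have $E(z)e^{-zr}\to e^{Z^3/3-yZ}$. Since $|\mu(\pm1/\theta)-\mu(0)|\le C\theta$, the bound \eqref{eq:descent} justifies dominated convergence. So $\theta\,\mathsf K(r,r')$ converges to the Airy kernel, and is at most $Ce^{-y-y'}$ in absolute value when $y,y'$ are bounded below. By Hadamard's inequality the Fredholm determinants converge.
\end{proof}

\begin{proof}[Proof of \textup{(E3)}]
We have $\inf_{0<\rho<1}\big(k/\rho+l/(1-\rho)\big)=(\sqrt k+\sqrt l)^2$. Restricting $\rho$ to a suitable compact subinterval raises the infimum by at most $\e N/4$. Apply Lemma \ref{lem:solv}(1) with $a_i=\rho$, $b_j=1-\rho$, $z=0$ and $yN^{1/3}=\e N/4+n^{1/4}/2$. Then $y\ge\kappa n^{1/6}$. A union bound over the $O(n^4)$ pairs $u,v$ and the Borel--Cantelli lemma complete the proof.
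\end{proof}

\end{document}
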